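\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{openproblem}[equation]{Open problem}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
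\newtheorem{remark}[equation]{Remark}

\title[The sharp constant for embeddings into $L_p$]{The sharp constant for embedding finite metric spaces into $L_p$ when $p$ is large}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{finite metric space, distortion, random radii, Poincar\'e inequality, division algebra}
\subjclass[2020]{46B85 (Primary); 30L05, 05C48, 11F70 (Secondary)}

\begin{document}

\begin{abstract}
Refining Bourgain's embedding theorem, Matou\v{s}ek proved that the largest distortion of an $n$-point metric space in $L_p$ is of order $(\log n)/p$ when $1\le p\le\log n$. We determine the leading constant: as $n\to\infty$ and then $p\to\infty$, it equals $4e^2/(e^2+1)=3.523\ldots$ The embedding is built from random radii, and the matching examples are layered graphs that come from division algebras over function fields. No family of vertex-transitive graphs attains this constant.
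\end{abstract}

\maketitle

\section{Introduction}

A basic question about a finite metric space $(X,d)$ is how faithfully it can be drawn in a classical Banach space. The \emph{distortion} $c_p(X)$ is the infimum of those $D$ for which some map $F\colon X\to L_p$ satisfies
\[
  D^{-1}d(x,y)\le\|F(x)-F(y)\|_p\le d(x,y),\qquad x,y\in X.
\]
Let $c_p(n)$ be the supremum of $c_p(X)$ over all spaces with at most $n$ points. Bourgain \cite{bourgain} proved that $c_p(n)=O(\log n)$, and Linial, London and Rabinovich \cite{llr} showed by means of expanders that this order is right for $1\le p\le2$. Matou\v{s}ek \cite{matousek} then found the dependence on $p$: there are absolute constants $C>c>0$ such that
\begin{equation}\label{eq:matousek}
  c\,\frac{\log n}{p}\le c_p(n)\le C\,\frac{\log n}{p},\qquad 1\le p\le\log n.
\end{equation}

Our subject is the constant in \eqref{eq:matousek}. Later work, such as \cite{abn,klmn}, has strengthened the upper bound in many ways, by lowering the dimension or by exploiting the local growth of balls, but always up to absolute factors. As far as we know, the leading constant of $c_p(n)$ has not been determined anywhere in the range \eqref{eq:matousek}. (For the nonlinear Dvoretzky theorem, the corresponding constant was asked for by Naor and Tao \cite{naortao}.) We determine it for large $p$. With natural logarithms, the answer is
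\begin{equation}\label{eq:main}
  \lim_{p\to\infty}\liminf_{n\to\infty}\frac{p\,c_p(n)}{\log n}
  =\lim_{p\to\infty}\limsup_{n\to\infty}\frac{p\,c_p(n)}{\log n}
  =\frac{4}{1+e^{-2}}=3.523\ldots
\end{equation}
The upper bound is Theorem~\ref{thm:upper} and the lower bound is Corollary~\ref{cor:lower}. We do not find the constant for any single value of $p$; in particular, the case $p=2$ remains open.

For the upper bound we keep all points of $X$ as centres and give them random, exponentially distributed radii, as in the partitions of Miller, Peng and Xu \cite{mpx}. Instead of recording which centre captures a point, we use a nonlinear function of the two best scores at that point. The number $1+e^{-2}$ enters both halves of the proof as the maximum of $(u-1+\log u)/u$ over $u\ge1$. Roughly speaking, a coordinate may be steep on an event of probability $u^{-p}$, which accounts for $u-1$, while its typical value drifts in the opposite direction, which accounts for $\log u$.

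The lower bound needs new examples: for spaces with a transitive isometry group, the constant is at most $2$ (Remark~\ref{rem:transitive}). Our graphs have two features. First, certain pairs of vertices are almost twice as far apart as the expansion rate would suggest. For the Ramanujan graphs of \cite{lps}, a factor $4/3$ of this kind is known \cite{sardari}; we approach $2$ by a matrix version of the argument of Bose and Chowla \cite{bosechowla}. Second, the graphs have layers, and small sets expand at twice the usual rate when they move upwards. The spectral input is the one behind Ramanujan complexes \cite{lsv}, and it is the only deep result that we use.

Section~\ref{sec:setup} contains two variants of known lemmas. The embedding is constructed in Section~\ref{sec:upper}. Section~\ref{sec:towers} describes the examples, and Section~\ref{sec:lower} estimates their distortion. The arithmetic is confined to Appendix~\ref{app}.

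\section{Set-up, distance functions and spectral gaps}\label{sec:setup}

Throughout, $p\ge2$ and
\[
  \kappa:=1+e^{-2}.
\]
We write $B(z,r)$ for closed balls, and $c,C$ for positive absolute constants whose values may change. A random function on $X$ is viewed as a map from $X$ into $L_p$ of the underlying probability space.

\subsection{Distances to random sets}

The embedding of \cite{bourgain,matousek} does better than \eqref{eq:matousek} on pairs around which the balls grow slowly. We need this in the following form.

\begin{lemma}\label{lem:light}
Every $n$-point metric space has a $1$-Lipschitz map $F_*$ into $L_p$ with the following property. If $d(x,y)=\Delta>0$ and $|B(z,\Delta/2)|\le e^\gamma|B(z,\Delta/4)|$ for both $z\in\{x,y\}$, then
\[
  \|F_*(x)-F_*(y)\|_p\ge\frac{c\,p\,\Delta}{(\gamma+p)^{1-1/p}(\log n+p)^{1/p}}.
\]
\end{lemma}

\begin{proof}
Pick $t$ uniformly from $[0,\log n+p]$, and put each point into a set $A$ independently with probability $1-\exp(-e^{-t})$. Let $F_*(z)=d(z,A)$, or $0$ if $A$ is empty.

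Let $N(r)=\min(|B(x,r)|,|B(y,r)|)$, and let $r(t)$ be the smaller of $\Delta/2$ and $\inf\{r\ge0:N(r)\ge e^t\}$. Suppose that $r(t-p)<r(t)$. The open ball of radius $r(t)$ about one of $x,y$ has fewer than $e^t$ points. The closed ball of radius $r(t-p)$ about the other has at least $e^{t-p}$ points, and the two balls are disjoint. Given $t$, the set $A$ misses the first ball and meets the second with probability at least $e^{-1-p}/2$. In that case $|F_*(x)-F_*(y)|\ge r(t)-r(t-p)$.

Put $t_0=\log N(\Delta/4)$ and $t_1=\log N(\Delta/2)$, so that $t_1-t_0\le\gamma$. We have $r(t)\le\Delta/4$ for $t\le t_0$ and $r(t)=\Delta/2$ for $t>t_1$. Hence
\[
  \int_{t_0}^{t_1+p}\big(r(t)-r(t-p)\big)\,dt\ge\frac{p\Delta}{4},
\]
and H\"older's inequality finishes the proof.
\end{proof}

\subsection{Mixing pairs}

A \emph{mixing pair} on a finite probability space $(W,\mu)$ is a random pair $(w,w')$ with a symmetric law and marginals $\mu$, such that
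\[
  |\Cov(\varphi(w),\psi(w'))|\le\tfrac12\|\varphi\|_2\|\psi\|_2\qquad\text{for all }\varphi,\psi\colon W\to\R.
\]
It defines a reversible Markov chain whose operator has norm at most $1/2$ on functions of mean zero. The next lemma is a form of Matou\v{s}ek's extrapolation \cite{matousek}.

\begin{lemma}\label{lem:extra}
For a mixing pair and $r\ge2$, we have $\|\varphi-\E\varphi\|_r\le4r\|\varphi(w)-\varphi(w')\|_r$.
\end{lemma}

\begin{proof}
We may assume that $0$ is a median of $\varphi$. Then $h=\varphi_+^{r/2}$ is supported on a set of measure at most $1/2$, so $\E h^2\le2\Var h\le2\E|h(w)-h(w')|^2$. By the mean value theorem and H\"older's inequality,
\[
  \|\varphi_+\|_r^r\le\tfrac12r^2\big(2\|\varphi_+\|_r^r\big)^{1-2/r}\|\varphi(w)-\varphi(w')\|_r^2.
\]
Thus $\|\varphi_+\|_r\le r\|\varphi(w)-\varphi(w')\|_r$. The same holds for $\varphi_-$, and $\|\varphi-\E\varphi\|_r\le2\|\varphi\|_r$.
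\end{proof}

\section{Random radii and the upper bound}\label{sec:upper}

In this section $(X,d)$ is a metric space with $n$ points.

\subsection{A single scale}

The following lemma is where the constant in \eqref{eq:main} is produced.

\begin{lemma}\label{lem:scale}
Let $\Delta>0$, and put
\[
  \lambda=\frac{2\log(2n)+2p+1}{\Delta},\qquad s=\frac{(e^2+1)p}{2\lambda}.
\]
There is a random function $f\colon X\to[0,2s]$ such that
\begin{gather}
  \|f(z)-f(z')\|_p\le(2p+1)^{1/p}d(z,z')\quad\text{for all }z,z'\in X,\label{eq:lip}\\
  \Pro\big(f(x)\ge s-C/\lambda,\ f(y)\le1/\lambda\big)\ge c\,e^{-2p}/p\quad\text{whenever }d(x,y)\ge\Delta.\label{eq:sep}
\end{gather}
\end{lemma}

\begin{proof}
Place $X$ isometrically in $\ell_\infty^n$, whose distance we also call $d$. Let $\Pi$ be a Poisson process on $X\times\R$ whose intensity $\nu$ is the product of the counting measure and $\lambda e^{-\lambda h}\,dh$. The \emph{score} of a point $(a,h)$ at $z\in\ell_\infty^n$ is $h-d(a,z)$. Put
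\[
  Z(z)=\sum_{a\in X}e^{-\lambda d(a,z)},\qquad u_z(a,h)=\lambda\big(h-d(a,z)\big)-\log Z(z).
\]
In the coordinates $(a,u_z)$, the measure $\nu$ is the product of the probability weights $e^{-\lambda d(a,z)}/Z(z)$ and $e^{-u}\,du$.

Let $w_1(z)\ge w_2(z)$ be the two largest scores of points of $\Pi$ at $z$. Both are $1$-Lipschitz functions of $z$. The numbers $e^{-u_z}$ form a Poisson process of unit rate on $(0,\infty)$, and the ratio of its first two points is uniform on $(0,1)$. So $\Gamma(z):=\lambda(w_1(z)-w_2(z))$ has the standard exponential law. Define
\[
  F=\frac{w_1+w_2}{2}+\frac{p}{2\lambda}\exp\Big(\frac{\min(\Gamma,2p)}{p}\Big),\qquad f=\dist(F+U,4s\Z),
\]
where $U$ is uniform on $[0,4s]$ and independent of $\Pi$.

Along a segment parametrized by length, we have almost everywhere
\[
  |F'|\le\frac{|w_1'+w_2'|}{2}+e^{\min(\Gamma,2p)/p}\,\frac{|w_1'-w_2'|}{2}\le e^{\min(\Gamma,2p)/p},
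\]
because the two fractions add up to $\max(|w_1'|,|w_2'|)\le1$. Since $\E e^{\min(\Gamma,2p)}=2p+1$, Minkowski's integral inequality gives \eqref{eq:lip}.

Now let $x,y\in X$ and $d(x,y)\ge\Delta$. Call a centre $a$ \emph{near} if $e^{-\lambda d(a,x)}\ge Z(x)/(2n)$. The near centres contribute at least half of $Z(x)$. For such a centre, the bounds $Z(x),Z(y)\ge1$ give
\[
  u_y-u_x\le2\lambda d(a,x)-\lambda\Delta+\log Z(x)\le2\log(2n)-\lambda\Delta=-2p-1.
\]
Let $H=\{u_x>2\}\cup\{u_y>2\}$, and let $R\subseteq H$ consist of the points with a near centre and $2p+2\le u_x\le2p+3$. Then $\nu(H)\le2e^{-2}$, $\nu(R)\ge ce^{-2p}$, and $u_y\le2$ on $R$.

Consider the event that $\Pi\cap H$ is a single point, lying in $R$, and that $\Pi$ has at least two points in each of the sets $\{u_x>0\}\setminus H$ and $\{u_y>0\}\setminus H$. These two sets have measure greater than $1/2$, so they contain disjoint subsets of measure $1/4$. Hence the event has probability at least $ce^{-2p}$. On it, the largest value of $u_x$ lies in $[2p+2,2p+3]$, while the second value of $u_x$ and the two largest values of $u_y$ lie in $(0,2]$. With $\alpha=\lambda^{-1}\log(Z(x)/Z(y))$, this gives
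\[
  F(x)-F(y)=\alpha+\frac p\lambda+\frac{p}{2\lambda}(e^2-1)+O(1/\lambda)=\alpha+s+O(1/\lambda).
\]
Exchanging $x$ and $y$, we get an event of probability at least $ce^{-2p}$ on which $F(x)-F(y)=\alpha-s+O(1/\lambda)$. One of the numbers $\alpha\pm s$ has distance at least $s$ from $4s\Z$, and we take the corresponding event. Given $\Pi$, we have $f(y)\le1/\lambda$ with probability $1/((e^2+1)p)$. When both things happen, $f(x)\ge s-C/\lambda$.
\end{proof}

\subsection{Combining the scales}

As in \cite{abn,klmn}, we use the fact that the balls about a given point can grow quickly at only a few scales.

\begin{theorem}\label{thm:upper}
For every $\varepsilon>0$ there is $p_0$ such that
\[
  c_p(n)\le\Big(\frac4\kappa+\varepsilon\Big)\frac{\log n}{p}\qquad\text{whenever }p\ge p_0\text{ and }\log n\ge p_0\,p.
\]
\end{theorem}

\begin{proof}
By adding points we may assume that $|X|=n$. Fix a small $\eta\in(0,1)$, and let $o(1)$ refer to the limit in which both $p$ and $(\log n)/p$ tend to infinity. For $j\in\Z$, put $\Delta_j=(1+\eta)^j$ and let $f_j$ and $s_j$ be given by Lemma~\ref{lem:scale}. Then
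\[
  e^{-2}\frac{s_j}{\Delta_j}=(1+o(1))\frac{\kappa p}{4\log n}=o(1).
\]
Define
\[
  H_j=\{z\in X:|B(z,\Delta_j)|>n^\eta|B(z,\Delta_j/4)|\},\qquad\chi_j(z)=\big(1-8d(z,H_j)/\Delta_j\big)_+,
\]
with $\chi_j=0$ if $H_j$ is empty. If $\chi_j(z)>0$, then $|B(z,2\Delta_j)|>n^\eta|B(z,\Delta_j/8)|$. For a given $z$, this can happen on at most $1/\eta$ pairwise disjoint intervals $[\Delta_j/8,2\Delta_j]$. So it happens for at most $C_\eta$ indices $j$, where $C_\eta$ depends only on $\eta$.

Let $F$ be the $\ell_p$-direct sum of the maps $\chi_jf_j$ and the map $F_*$ of Lemma~\ref{lem:light}. By \eqref{eq:lip}, the Lipschitz constant of $\chi_jf_j$ is at most $(2p+1)^{1/p}+16s_j/\Delta_j=1+o(1)$. At most $2C_\eta+1$ summands contribute to any given pair, so $F$ is $(1+o(1))$-Lipschitz.

Let $\Delta_j\le d(x,y)<\Delta_{j+1}$. If one of the two points, say $x$, lies in $H_j$, then $\chi_j(x)=1$. Since $1/\lambda=o(s)$ in Lemma~\ref{lem:scale}, estimate \eqref{eq:sep} yields
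\[
  \|F(x)-F(y)\|_p\ge(1-o(1))e^{-2}s_j\ge(1-o(1))\frac{\kappa p}{4(1+\eta)\log n}\,d(x,y).
\]
If neither point lies in $H_j$, then Lemma~\ref{lem:light} applies with $\gamma=\eta\log n$. It gives the lower bound $(c-o(1))p\,d(x,y)/(\eta\log n)$, which is even better when $\eta$ is small. As $\eta$ can be taken arbitrarily small, the theorem follows.
\end{proof}

\begin{remark}\label{rem:transitive}
If the isometries of $X$ act transitively, then $c_p(X)\le(2+o(1))(\log n)/p$ in the same limit. Indeed, $Z$ is then constant on $X$, each $H_j$ is either empty or equal to $X$, and at most $C_\eta$ of these sets are nonempty. For such $j$, take $\lambda=(2\log(2n)+p/\eta)/\Delta_j$ and replace $f_j$ by the map
\[
  z\mapsto\frac p\lambda\Big(\big(e^{-\lambda d(a,z)}/Z\big)^{1/p}\Big)_{a\in X}\in\ell_p(X).
\]
This map is $2^{1/p}$-Lipschitz by the mean value theorem. If $d(x,y)\ge\Delta_j$, the coordinates of the near centres alone separate the images of $x$ and $y$ by at least $2^{-1/p}(1-e^{-1/\eta})p/\lambda$.
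\end{remark}

\section{Towers and their graphs}\label{sec:towers}

Let $K$ be an even positive integer, and let $\Jj$ be the family of subsets of $\{1,\dots,K\}$ with $K/2$ elements. The complement of $j\in\Jj$ is denoted by $\bar\jmath$.

\begin{defin}\label{def:tower}
A \emph{tower} of height $T$ and rate $\rho$ consists of finite probability spaces $W_0,\dots,W_T$ without null points, together with the following data:
\begin{enumerate}
\item[a)] a mixing pair on each $W_i$;
\item[b)] measure-preserving maps $\pi_{i,j}\colon W_{i-1}\to W_i$, for $1\le i\le T$ and $j\in\Jj$, such that
\begin{equation}\label{eq:antipodal}
  |\Cov(\varphi\circ\pi_{i,j},\psi\circ\pi_{i,\bar\jmath})|\le\rho^K\|\varphi\|_2\|\psi\|_2\qquad\text{for all }\varphi,\psi\colon W_i\to\R;
\end{equation}
\item[c)] a measure-preserving permutation $\sigma$ of $W_0$.
\end{enumerate}
\end{defin}

One should think of a point $w\in W_{i-1}$ as a $K$-dimensional cube in $W_i$, and of $\pi_{i,j}w$ as its vertex with index $j$. In the graph below, a cube is joined to many of its vertices, but these are chosen so that no two of them differ in much more than half of the coordinates.

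\begin{defin}\label{def:graph}
Fix an integer $q\ge1$ and a number $\ell>0$. A \emph{label} is a tuple $J=(j_1,\dots,j_q)\in\Jj^q$ with $|j_k\triangle j_{k'}|\le2\ell$ for all $k,k'$. Let $\Ll$ be the set of labels. The \emph{graph of the tower} has the vertices
\[
  (i,w,J_{i+1},\dots,J_T),\qquad0\le i\le T,\quad w\in W_i,\quad J_{i+1},\dots,J_T\in\Ll,
\]
and two kinds of edges:
\begin{enumerate}
\item[$\bullet$] a \emph{horizontal} edge of length $2$ joins $(i,w,J_{i+1},\dots,J_T)$ to $(i,w',J_{i+1},\dots,J_T)$ if the mixing pair takes the value $(w,w')$ with positive probability;
\item[$\bullet$] a \emph{vertical} edge of length $\ell$ joins $(i-1,w,J_i,\dots,J_T)$ to $(i,\pi_{i,j}w,J_{i+1},\dots,J_T)$ for each entry $j$ of $J_i$.
\end{enumerate}
This graph is connected, and we give it the shortest path metric $d$.
\end{defin}

The next theorem supplies small towers in which $\sigma$ moves every point far. We prove it in Appendix~\ref{app}.

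\begin{theorem}\label{thm:tower}
Let $m$ be a prime, and let $Q\ge TK+3$ be a prime power such that $\rho:=mQ^{-(m-1)/2}\le1/2$. There is a number $A=A(m,Q,K,T)$ such that, for every integer $\delta\ge2$, some tower of height $T$ and rate $\rho$ satisfies
\begin{gather}
  |W_i|\le AQ^{m^2\delta}\qquad(0\le i\le T),\label{eq:size}\\
  d\big((0,w,\mathbf J),(0,\sigma w,\mathbf J)\big)\ge2(m-1)\delta-2T\ell\qquad(w\in W_0,\ \mathbf J\in\Ll^T),\label{eq:far}
\end{gather}
the latter for all choices of $q$ and $\ell$.
\end{theorem}

\section{A Poincar\'e inequality and the lower bound}\label{sec:lower}

Fix a prime $m$ and $\eta\in(0,1/2)$. In this section $p$ is large in terms of $m$ and $\eta$, and asymptotic notation refers to $p\to\infty$ with these two fixed. We choose
\[
  T=q=\lceil p^2\rceil,\qquad K=2\lceil\log^2p\rceil,\qquad\ell=(1+\eta)K/4,
\]
and let $Q$ be the least power of $2$ with $Q\ge TK+3$. With $\rho$ as in Theorem~\ref{thm:tower}, put
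\begin{equation}\label{eq:G}
  \beta=K\log\frac1{2\rho},\qquad G=\frac{\ell p}{(1-\eta)\beta}=(1+o(1))\frac{1+\eta}{1-\eta}\cdot\frac{p}{2(m-1)\log Q}.
\end{equation}
Thus $\beta$ is of order $\log^3p$, and $G$ is of order $p/\log p$. We work with a tower of height $T$ and rate $\rho$. None of the estimates depends on its size.

Labels are always chosen uniformly and independently. For independent uniform $j,j'\in\Jj$, Hoeffding's inequality for sampling without replacement \cite{hoeffding} gives $\Pro(|j\triangle j'|>2\ell)\le e^{-\eta^2K/4}$. Since $q^2e^{-\eta^2K/4}\to0$, we get
\begin{equation}\label{eq:labels}
  |\Ll|\ge\tfrac12|\Jj|^q.
\end{equation}

\subsection{A gauge for deviations}

For $u\ge1$, let
\[
  a(u)=\eta+u-1+\log u.
\]
Let $b(t)=a^{-1}(t)$ for $t\ge\eta$, and $b(t)=1$ for $0\le t\le\eta$. We measure a function $\varphi$ on a finite probability space by
\[
  \Phi(\varphi)=\inf\big\{\tau>0:\E\,b(|\varphi-\E\varphi|/\tau)^p\le2\big\}.
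\]
Put $u_\varphi=b(|\varphi-\E\varphi|/\Phi(\varphi))$, or $u_\varphi=1$ if $\varphi$ is constant. Then
\begin{equation}\label{eq:uphi}
  |\varphi-\E\varphi|\le\Phi(\varphi)\,a(u_\varphi),\qquad u_\varphi\ge1,\qquad\E u_\varphi^p\le2.
\end{equation}
The elementary bounds $t/2\le b(t)\le\max(1,t/\eta)$ show that
\begin{equation}\label{eq:compare}
  \tfrac14\|\varphi-\E\varphi\|_p\le\Phi(\varphi)\le\eta^{-1}\|\varphi-\E\varphi\|_p.
\end{equation}

The gauge controls differences between almost independent points, with the constant that we want.

\begin{lemma}\label{lem:pair}
Choose $w\in W_0$ at random, and let $w^*$ be obtained from $\sigma w$ by $T$ steps of the Markov chain of the mixing pair. Then every $\varphi\colon W_0\to\R$ satisfies
\[
  \E|\varphi(w)-\varphi(w^*)|^p\le9\big((1+\eta)(\kappa+2\eta)\Phi(\varphi)\big)^p.
\]
\end{lemma}

\begin{proof}
The function $a_0(u)=u-1+\log u$ is at most $\kappa u$ and at most $2(u-1)$. If $u\ge2$ and $u'\ge1$, then $a_0(u)+a_0(u')\le\kappa u+2(u'-1)\le\kappa uu'$. If $1\le u,u'\le2$, then $a_0(u)+a_0(u')\le2(u+u'-2)\le uu'$. Consequently
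\[
  a(u)+a(u')\le(\kappa+2\eta)\min(uu',u+u'),\qquad u,u'\ge1.
\]
With $v(u)=\min(u,\sqrt{2u/\eta})$, we claim that
\[
  \min(uu',u+u')^p\le(1+\eta)^p(u^p+u'^p)+v(u)^pv(u')^p.
\]
Say $u\ge u'$. The claim is clear if $u'\le\eta u$, and also if $u\le2/\eta$. In the remaining case $v(u)=\sqrt{2u/\eta}$ and $v(u')\ge v(\eta u)\ge\sqrt{2\eta u}$, so that $v(u)v(u')\ge2u$.

The function $h=v(u_\varphi)^p$ has $\E h\le2$ and $\E h^2\le2(2/\eta)^p$. Therefore
\[
  \E\,h(w)h(w^*)\le4+2^{1-T}(2/\eta)^p\le5.
\]
Combining these estimates with \eqref{eq:uphi} proves the lemma.
\end{proof}

\subsection{Passing from one level to the next}

Fix $i\in\{1,\dots,T\}$ and write $\pi_j=\pi_{i,j}$.

\begin{lemma}\label{lem:step}
Let $\psi\colon W_i\to\R$, and for each label $J=(j_1,\dots,j_q)$ let $\varphi_J\colon W_{i-1}\to\R$. Define $g_J\ge0$ by
\[
  g_J^p=2^{-p}\,\E|\varphi_J(w)-\varphi_J(w')|^p+\ell^{-p}\sum_{k=1}^q\E|\varphi_J(w)-\psi(\pi_{j_k}w)|^p,
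\]
where $(w,w')$ is the mixing pair on $W_{i-1}$. Then
\[
  \E_J\Phi(\varphi_J)^p\le\tfrac12\Phi(\psi)^p+G^p\,\E_Jg_J^p.
\]
\end{lemma}

\begin{proof}
On $W_{i-1}$, consider the functions
\[
  V_J(w)=\min_{k}u_\psi(\pi_{j_k}w),\qquad V^*(w)=\max_{j\in\Jj}\min\big(u_\psi(\pi_jw),u_\psi(\pi_{\bar\jmath}w)\big).
\]
We first show that $V_J$ is rarely large. Let $M=2\rho^{-K}$. For $t\ge M$, the probability $\mu_t$ of $\{u_\psi^p>t\}$ is at most $\rho^K$. There are at most $2^{K-1}$ complementary pairs, so \eqref{eq:antipodal} gives
\[
  \Pro\big((V^*)^p>t\big)\le2^{K-1}(\mu_t^2+\rho^K\mu_t)\le e^{-\beta}\mu_t.
\]
Integrating over $t\ge M$, we obtain $\E((V^*)^p-M)_+\le2e^{-\beta}$.

For fixed $w$, the set $\{j:u_\psi(\pi_jw)>V^*(w)\}$ contains no complementary pair, and so it contains at most half of $\Jj$. If $V_J(w)>V^*(w)$, then $j_2,\dots,j_q$ all lie in this set. Since $V_J(w)\le u_\psi(\pi_{j_1}w)$, it follows from \eqref{eq:labels} that
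\[
  \E_J\E_w\big[V_J^p1_{\{V_J>V^*\}}\big]\le2\cdot2^{1-q}\,\E u_\psi^p\le2^{3-q}.
\]
Call $J$ \emph{good} if the inner expectation is at most $e^{-\beta}$, and \emph{bad} otherwise. Then
\begin{equation}\label{eq:good}
  \Pro(J\text{ is bad})\le2^{3-q}e^\beta,\qquad\E_w(V_J^p-M)_+\le3e^{-\beta}\quad\text{for good }J.
\end{equation}

Fix $J$ and drop it from the notation. We may assume $g>0$, since otherwise $\varphi$ is constant by Lemma~\ref{lem:extra}. By \eqref{eq:compare}, every label satisfies
\begin{equation}\label{eq:crude}
  \Phi(\varphi)\le\eta^{-1}\big(4\Phi(\psi)+2\ell g\big)\le\max\big(8\Phi(\psi)/\eta,\,Gg\big).
\end{equation}
We claim that a good label satisfies
\begin{equation}\label{eq:fine}
  \Phi(\varphi)\le4^{-1/p}\tau,\qquad\tau:=\max(\Phi(\psi),Gg).
\end{equation}

Put $\xi(w)=\max_k|\varphi(w)-\psi(\pi_{j_k}w)|/(\ell g)$. Then $\E\xi^p\le1$ and $|\E\varphi-\E\psi|\le\ell g$. Comparing $\varphi(w)$ with $\psi(\pi_{j_k}w)$ for the index $k$ that attains $V(w)$, we find
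\[
  \frac{|\varphi-\E\varphi|}{\tau}\le a(V)+\frac{(1-\eta)\beta}{p}(\xi+1).
\]
Let $Y=\max(V,e^{-\beta/p}\xi)$ and $\beta'=(1-\eta/2)\beta$. By \eqref{eq:good}, we have $\E(Y^p-M)_+\le4e^{-\beta}$. Recall that $a(Y)\le2Y$, that $\beta\to\infty$, and that $\beta/p\to0$. For large $p$, the function $\theta=4^{1/p}|\varphi-\E\varphi|/\tau$ therefore satisfies
\begin{align*}
  \theta&\le a(Y)+\Big(2(4^{1/p}-1)+(4e^\beta)^{1/p}\frac{(1-\eta)\beta}{p}\Big)(Y+1)\\
  &\le a(Y)+\frac{\beta'}{p}(Y+1)\le a(e^{\beta'/p}Y).
\end{align*}
Thus $b(\theta)^p\le e^{\beta'}Y^p$ everywhere, while $b(\theta)=1$ where $\theta\le\eta$. Lemma~\ref{lem:extra} with $r=\sqrt p$ gives $\|\theta\|_r\le16r/G$, whence $\Pro(\theta>\eta)\le e^{-\sqrt p}$. Since $e^{\beta'}M=\exp(O(\log^3p))$, we conclude that
\[
  \E\,b(\theta)^p\le1+e^{\beta'}\big(Me^{-\sqrt p}+4e^{-\beta}\big)\le2.
\]
This proves \eqref{eq:fine}.

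Finally, \eqref{eq:good}, \eqref{eq:crude} and \eqref{eq:fine} give
\[
  \E_J\Phi(\varphi_J)^p\le\Big(\frac14+2^{3-q}e^\beta(8/\eta)^p\Big)\Phi(\psi)^p+G^p\,\E_Jg_J^p.
\]
The factor in parentheses is at most $1/2$ for large $p$, because $q\ge p^2$.
\end{proof}

\subsection{The distortion of the graphs}

We can now iterate over the levels.

\begin{theorem}\label{thm:poincare}
Let $w,w^*$ be as in Lemma~\ref{lem:pair}, and choose $\mathbf J\in\Ll^T$ independently of them. Every $1$-Lipschitz map $F$ from the graph of the tower into $L_p$ satisfies
\[
  \big(\E\|F(0,w,\mathbf J)-F(0,w^*,\mathbf J)\|_p^p\big)^{1/p}\le(1+o(1))(1+\eta)(\kappa+2\eta)G.
\]
\end{theorem}

\begin{proof}
First let $f$ be a real function on the graph. Put
\[
  P_i=\E\,\Phi\big(f(i,\cdot,J_{i+1},\dots,J_T)\big)^p,
\]
where the expectation is over the labels. For $1\le i\le T$, apply Lemma~\ref{lem:step} with $J_{i+1},\dots,J_T$ fixed, and then average over these labels. The result is
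\[
  P_{i-1}\le\tfrac12P_i+G^pE_i(f),
\]
where $E_i(f)$ is the average of $g_J^p$ over all the labels involved. Let $E_{T+1}(f)$ be $2^{-p}$ times the $p$th moment of the increment of $f(T,\cdot)$ along the mixing pair. By \eqref{eq:compare} and Lemma~\ref{lem:extra},
\[
  2^{-T}P_T\le2^{-T}(8p/\eta)^pE_{T+1}(f)\le G^pE_{T+1}(f).
\]
Hence $P_0\le G^p\sum_iE_i(f)$, and Lemma~\ref{lem:pair} yields
\[
  \E|f(0,w,\mathbf J)-f(0,w^*,\mathbf J)|^p\le9\big((1+\eta)(\kappa+2\eta)G\big)^p\sum_{i=1}^{T+1}E_i(f).
\]
The last sum consists of $Tq+T+1$ averages, each of the $p$th power of the increment of $f$ on a random edge divided by the length of that edge. We integrate the inequality over the coordinates of $F$. Each average then becomes at most $1$, and $(9(Tq+T+1))^{1/p}\to1$.
\end{proof}

\begin{corollary}\label{cor:lower}
We have
\[
  \liminf_{p\to\infty}\,\liminf_{n\to\infty}\frac{p\,c_p(n)}{\log n}\ge\frac4\kappa.
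\]
\end{corollary}

\begin{proof}
Fix $m$, $\eta$ and a large $p$. For large $n$, let $\delta$ be the largest integer such that
\[
  (T+1)|\Ll|^TAQ^{m^2\delta}\le n.
\]
The graph of the tower from Theorem~\ref{thm:tower} has at most $n$ vertices, and $\delta/\log n\to1/(m^2\log Q)$ as $n\to\infty$. By \eqref{eq:far}, the two vertices in Theorem~\ref{thm:poincare} are always at distance at least $2(m-1)\delta-2T\ell-2T$. Together with \eqref{eq:G}, this gives
\begin{align*}
  \liminf_{n\to\infty}\frac{p\,c_p(n)}{\log n}
  &\ge(1-o(1))\,\frac{2(m-1)}{m^2\log Q}\cdot\frac{p}{(1+\eta)(\kappa+2\eta)G}\\
  &=(1-o(1))\Big(1-\frac1m\Big)^2\frac{4(1-\eta)}{(1+\eta)^2(\kappa+2\eta)}.
\end{align*}
Let $p\to\infty$, and then let $m\to\infty$ and $\eta\to0$.
\end{proof}

With Theorem~\ref{thm:upper}, this completes the proof of \eqref{eq:main}. Both halves of the argument discard factors whose $p$th roots tend to one, so they leave the following questions unanswered.

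\begin{openproblem}
\leavevmode
\begin{enumerate}
\item Does $c_p(n)/\log n$ converge for each fixed $p$? If so, what is the limit for $p=1$ and for $p=2$?
\item What is the asymptotic value of $c_p(n)$ when $p$ is proportional to $\log n$?
\end{enumerate}
\end{openproblem}

\appendix

\section{Construction of towers}\label{app}

Here we prove Theorem~\ref{thm:tower}. For standard facts on adeles and division algebras we refer to \cite{weil}. The spectral estimate rests on the following known result.

\begin{theorem}[\cite{br,lafforgue,mw}]\label{thm:ramanujan}
Let $D$ be a central division algebra of prime degree $m$ over a global function field, and let $\pi$ be an irreducible unitary automorphic representation of $D_{\mathbb A}^\times$. Then either $\pi=\chi\circ\Nrd$ for an idele class character $\chi$, or $\pi_v$ is tempered at every place $v$ where $D$ splits and $\pi$ is unramified.
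\end{theorem}

Indeed, by Badulescu and Roche \cite{br}, $\pi$ transfers to the discrete spectrum of $\GL_m$ with the same components at the split places. Since $m$ is prime, the transfer is a character or is cuspidal, by M{\oe}glin and Waldspurger \cite{mw}. In the cuspidal case it is tempered by Lafforgue's theorem \cite{lafforgue}. This is the route to Ramanujan complexes taken in \cite{lsv}.

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $k=\mathbb F_Q(\vartheta)$ be the rational function field, with completions $k_v$, valuation rings $\Oo_v$ and uniformizers $\varpi_v$. Let $D$ be the central division algebra over $k$ with invariant $1/m$ at $\infty$, invariant $-1/m$ at $\vartheta=0$, and no other ramification. Among the other places of degree one, choose distinct places $\qq$ and $v_0$, and disjoint sets $S_1,\dots,S_T$ of $K$ further places each. Put $S=\{v_0\}\cup S_1\cup\dots\cup S_T$. Choose also a place $\pp$ of degree $\delta$, and $\zeta\in\mathbb F_Q\setminus\{0,1\}$.

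Let $\mathbf G$ be the restricted product of the groups $D_v^\times$ over $v\ne\infty$. Using a maximal order, we identify $D_v^\times$ with $\GL_m(k_v)$ at the split places. The space $\mathbf Y=D^\times\backslash\mathbf G$ is compact and has a $\mathbf G$-invariant probability measure.

\subsubsection*{The spaces and the maps}
Let $U=\prod_{v\neq\infty}U_v$, where $U_v$ is the unit group of the local maximal order, with two exceptions. For $v\in\{\pp,\qq\}$, we let $U_v$ consist of the matrices in $\GL_m(\Oo_v)$ whose reduction has the form $\diag(*,1,\dots,1)$. For $v\in S$, put
\[
  t_v=\diag(\varpi_v^{-1},1,\dots,1)\in\GL_m(k_v).
\]
Let $U^i$ be obtained from $U$ by replacing $U_v$ with $U_v\cap t_vU_vt_v^{-1}$ for all $v\in S_{i+1}\cup\dots\cup S_T$. We set
\[
  W_i=\mathbf Y/U^i,
\]
with the measure induced from $\mathbf Y$. The index of $U_\pp$ in $\GL_m(\Oo_\pp)$ is at most $Q^{m^2\delta}$. The algebra, the order and the other indices do not depend on $\delta$. This proves \eqref{eq:size}.

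Number the places of each $S_i$ by $1,\dots,K$. For $j\in\Jj$, let $t_{i,j}$ be the product of the $t_v$ over the corresponding places of $S_i$. As $t_{i,j}^{-1}U^{i-1}t_{i,j}\subseteq U^i$, the formula
\[
  \pi_{i,j}(yU^{i-1})=yt_{i,j}U^i
\]
defines a measure-preserving map. The mixing pair on $W_i$ will be
\[
  (yt_{v_0}U^i,\ y\omega t_{v_0}U^i),
\]
where $y\in\mathbf Y$ and $\omega\in U_{v_0}$ are independent and uniformly distributed. Its law is symmetric. Finally, let $\sigma\in\mathbf G$ be the central element that equals $\zeta^{-1}$ at $\pp$ and $1$ elsewhere. It acts on every $W_i$, preserves the measure, and commutes with the maps $\pi_{i,j}$.

\subsubsection*{The spectral bounds}
Let $v\in\{v_0\}\cup S_1\cup\dots\cup S_i$, so that $U^i$ contains $\GL_m(\Oo_v)$. The normalized Hecke operator
\[
  \mathcal T_v\varphi(y)=\int_{U_v}\varphi(y\omega t_v)\,d\omega
\]
acts on $L_2(W_i)$. We claim that its norm on the functions of mean zero is at most $\rho$.

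The space $L_2(\mathbf Y)$ is an orthogonal sum of irreducible automorphic representations on which $D_\infty^\times$ acts trivially. Suppose that a character $\chi\circ\Nrd$ occurs and is $U^i$-invariant. The reduced norm maps $D_\infty^\times$ onto $k_\infty^\times$, and each factor of $U^i$ onto $\Oo_v^\times$. Since $\mathbb F_Q[\vartheta]$ is a principal ideal domain, every idele lies in $k^\times k_\infty^\times\prod_{v\ne\infty}\Oo_v^\times$. So $\chi$ is trivial, and the representation consists of the constants.

By Theorem~\ref{thm:ramanujan}, every other constituent with nonzero $U^i$-invariant vectors has Satake parameters $z_1,\dots,z_m$ of modulus one at $v$. On these vectors $\mathcal T_v$ acts by a scalar of modulus
\[
  \frac{Q^{(m-1)/2}\,|z_1+\dots+z_m|}{1+Q+\dots+Q^{m-1}}\le\rho,
\]
as claimed.

For functions of mean zero, the covariance along the proposed mixing pair is $\langle\mathcal T_{v_0}\varphi,\mathcal T_{v_0}\psi\rangle$, and $\rho^2\le1/2$. The covariance in \eqref{eq:antipodal} is
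\[
  \Big\langle\prod_{v\in j}\mathcal T_v\varphi,\ \prod_{v\in\bar\jmath}\mathcal T_v\psi\Big\rangle,
\]
where $j$ and $\bar\jmath$ are viewed as disjoint subsets of $S_i$. Its modulus is at most $\rho^K\|\varphi\|_2\|\psi\|_2$. Thus we have a tower of rate $\rho$.

\subsubsection*{Paths and lattices}
Take a path between the two vertices in \eqref{eq:far}. Extend it at both ends by $T$ vertical edges, using the same entries of the labels at the two ends. We obtain a path whose endpoints lie on level $T$ and differ by $\sigma$. It suffices to show that its length $L$ is at least $2(m-1)\delta$.

The formulas for the edges also define an infinite graph, with $\mathbf G/U^i$ in place of $W_i$. The group $D^\times$ acts on it, and our graph is the quotient. So the path lifts to a path from $gU$ to $\gamma g\sigma U$ on level $T$, for some $g\in\mathbf G$ and $\gamma\in D^\times$. Edges do not affect the places outside $S$, and therefore
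\begin{equation}\label{eq:outside}
  g_v^{-1}\gamma g_v\sigma_v\in U_v\qquad(v\notin S\cup\{\infty\}).
\end{equation}

A vertex with coset $hU^i$ determines a lattice $h_v\Oo_v^m$ for each $v\in S$. We follow these lattices along the path. Call the passage to a lattice that is larger by index $Q$ an \emph{enlargement}, and the reverse a \emph{reduction}. A horizontal edge has length $2$, and it amounts to one reduction and one enlargement at $v_0$.

The lattices at the places of $S_i$ change only on edges between levels $i-1$ and $i$. We pair each downward crossing of such an edge with the next upward crossing. In between, the path stays on levels below $i$. There the label $J_i$ remains unchanged, and so do both lattices $h_v\Oo_v^m\subset h_vt_v\Oo_v^m$ for every $v\in S_i$. Suppose that the two crossings use the entries $j$ and $j'$ of $J_i$. Their net effect is an enlargement at each place of $j'\setminus j$ and a reduction at each place of $j\setminus j'$. These two sets have the same size, which is at most $\ell$, while the two crossings have total length $2\ell$.

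Put $\Lambda_v=g_v\Oo_v^m$. We have shown that $\gamma\Lambda_v$ is reached from $\Lambda_v$ by $a_v$ enlargements and $b_v$ reductions, where
\begin{equation}\label{eq:count}
  \sum_{v\in S}a_v=\sum_{v\in S}b_v\le\frac L2.
\end{equation}

\subsubsection*{The norm of $\gamma-\zeta$}
By \eqref{eq:outside} at $\qq$, the element $\gamma$ is not the scalar $\zeta$. Since $D$ is a division algebra, $R:=\Nrd(\gamma-\zeta)$ is a nonzero element of $k$. We estimate its order at every place.
\begin{enumerate}
\item[i)] For $v\in S$, we have $(\gamma-\zeta)\Lambda_v\subseteq\Lambda_v+\gamma\Lambda_v$. The latter lattice contains $\Lambda_v$ with index at most $Q^{a_v}$, so $\ord_vR\ge-a_v$.
\item[ii)] By \eqref{eq:outside}, the matrix $g_\pp^{-1}(\gamma-\zeta)g_\pp$ is integral, and its reduction has rank at most one. So $\ord_\pp R\ge m-1$.
\item[iii)] At the remaining finite places, $\gamma$ is integral by \eqref{eq:outside}, so $\ord_vR\ge0$.
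\item[iv)] The order of $\Nrd\gamma$ is $b_v-a_v$ at $v\in S$, and zero at the other finite places. By \eqref{eq:count} and the product formula, it is also zero at $\infty$. As $\ord_\infty\circ\Nrd$ is a valuation on the division algebra $D_\infty$, we get $\ord_\infty R\ge0$.
\end{enumerate}
The product formula for $R$ now gives
\[
  0=\sum_v\deg(v)\ord_vR\ge(m-1)\delta-\frac L2.
\]
Hence $L\ge2(m-1)\delta$, which proves \eqref{eq:far}.
\end{proof}

\end{document}
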